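\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Observation}[Theorem]{Observation}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\hTT}{\widehat{\mathbb{T}}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\QQ}{\mathbb{Q}}

\begin{document}

\title{A Bertini theorem\\ for the ampleness of cotangent bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y\subset\PP^M$ be any smooth projective variety over an algebraically closed field of characteristic $\neq2$. We prove that a general $n$-dimensional linear section of $Y$ has ample cotangent bundle, provided that $\dim Y$ and the codimension of the flex lines among the tangent lines of $Y$ exceed an explicit bound depending only on $n$. In characteristic zero, conversely, ampleness forces that codimension to be at least $n/2$.

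For complete intersections the bounds are much smaller, in any characteristic. The conclusion holds for {\sl every} smooth complete intersection of dimension and codimension at least $3n-2$ and of degrees at least $72n^2$.
\end{abstract}

\maketitle

\section{\bf Introduction}

Ampleness of the cotangent bundle is one of the strongest algebraic forms of hyperbolicity. It excludes entire curves, it makes all complex subvarieties of general type, and by Lang's conjecture it should leave only finitely many rational points. One would therefore like to know how common this property is.

Debarre~\cite{Deb} predicted it for general complete intersections in $\PP^N$ of large degrees, whose codimension $c$ is at least their dimension $n$. After the partial results of Brotbek~\cite{Br1,Br2}, this was proved by Xie~\cite{Xie1} and by Brotbek--Darondeau~\cite{BD}. The degree bounds were improved by Deng~\cite{Deng} and, for $c\geqslant 2n-2$, by Coskun--Riedl~\cite{CR}. Other ambient varieties are treated in~\cite{BD}, and in~\cite{Xie2}, which allows several almost proportional polarizations.

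All these theorems require general equations, taken from the complete linear systems of powers of ample line bundles. Linear sections of a {\sl given} embedded variety were understood for special varieties, such as Bogomolov's products of many factors with big cotangent bundle (see~\cite{Deb}). This leads to the

\medskip\noindent
{\bf Question.} {\em Which smooth projective varieties $Y\subset\PP^M$ have linear sections of a prescribed dimension $n$ with ample cotangent bundle?}

\medskip
We answer it, up to the size of the bounds, by one invariant of local projective geometry. We work over an algebraically closed field $\K$.

\begin{Definition}
Assume $\operatorname{char}\K\neq2$, and let $\II\colon \mathsf{Sym}^2T_Y\to N_{Y/\PP^M}$ be the second fundamental form of $Y$ (see~\cite{GH}). The {\sl flex lines} are the tangent lines with contact of order at least three. They form the closed subset
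$\mathsf{Flex}(Y):=\{[p]:\II(p,p)=0\}$
of the bundle $\PP(T_Y)$ of tangent directions. We set:
\[
\kappa(Y):=\min\big\{\dim Y,\ \operatorname{codim}\mathsf{Flex}(Y)\big\},
\]
with $\kappa(Y)=\dim Y$ when there is no flex line.
\end{Definition}

\begin{Theorem}\label{main}
For all integers $n\geqslant1$, $a\geqslant0$, there is an explicit integer $\kappa_0(n,a)$ with the following property. Let $Y\subset\PP^M$ be any smooth projective variety, in characteristic $\neq2$.
\begin{itemize}
\item[\bf(i)] If $\kappa(Y)\geqslant\kappa_0(n,a)$, then $\Omega_X(-a)$ is ample for a general $n$-dimensional linear section $X$ of $Y$.
\item[\bf(ii)] If $\operatorname{char}\K=0$ and $2\kappa(Y)<n\leqslant\dim Y$, then $\Omega_X(1)$ fails to be nef for every transverse $n$-dimensional linear section $X$ of $Y$.
\end{itemize}
One has $\kappa_0(n,0)\leqslant(2n)^{Cn^2}$ for an absolute constant $C$.
\end{Theorem}

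Thus, in characteristic zero, the largest dimension of a linear section with ample cotangent bundle tends to infinity if and only if $\kappa(Y)$ does. Nothing is assumed about the degree, the equations or the Kodaira dimension of $Y$, and the linear system need not be complete.

\begin{Corollary}\label{cor}
In characteristic $\neq2$, general $n$-dimensional linear sections of a smooth $m$-dimensional variety $Y\subset\PP^M$ have ample cotangent bundle in each of the following cases, where $\kappa_0=\kappa_0(n,0)$ and $m\geqslant\kappa_0$:
\begin{itemize}
\item[\bf(1)] the linear system separates all subschemes of length three;
\item[\bf(2)] $Y$ is cut out by quadrics, and its lines through any point form a family of dimension at most $m-1-\kappa_0$;
\item[\bf(3)] $\operatorname{char}\K=0$, the bundle $\Omega_Y(1)$ is nef, and $m\geqslant2\kappa_0$.
\end{itemize}
\end{Corollary}

For instance, {\bf(2)} applies to the Pl\"ucker embedding of $\mathrm{Gr}(p,p+q)$ once $(p-1)(q-1)\geqslant\kappa_0$. For complete intersections, we obtain a form of Debarre's statement in which the equations are arbitrary.

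\begin{Theorem}\label{ci}
In any characteristic, let $Y\subset\PP^M$ be any smooth complete intersection of dimension $m\geqslant3n-2$, codimension $c\geqslant3n-2$, and degrees $d_1,\dots,d_c\geqslant d$. If $a\geqslant0$ and:
\[
(d-1)\,c\ \geqslant\ 4\,(a+2)\,(3n-2)^3,
\]
then $\Omega_X(-a)$ is ample for a general $n$-dimensional linear section $X$ of $Y$.
\end{Theorem}

For $a=0$, it suffices that $d\geqslant72n^2$, or that $d\geqslant2$ and $c\geqslant216n^3$. The dimension $3n-2$ is optimal for this twisted statement, see Proposition~\ref{optimal}.

\begin{Corollary}\label{translates}
Let $H_1,\dots,H_c\subset\PP^N$ be arbitrary smooth hypersurfaces of degrees at least $72(N-c)^2$, where $(3N-2)/4\leqslant c<N$. For general $g_1,\dots,g_c\in\mathrm{PGL}_{N+1}$, the intersection $g_1H_1\cap\cdots\cap g_cH_c$ has ample cotangent bundle.
\end{Corollary}

We do not expect $\kappa_0$ to be close to optimal. Also, Theorem~\ref{ci} says nothing about $n\leqslant c<3n-2$, so our results do not contain those of~\cite{BD,Xie1,Xie2} on general equations.

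\medskip
Section~\ref{strategy} describes the method. Section~\ref{multi} reduces ampleness to inequalities between multidegrees. Section~\ref{elim} derives such inequalities by an elimination trick, and proves Theorem~\ref{ci}. Section~\ref{hidden} is the heart of the proof of Theorem~\ref{main}, which is completed in Section~\ref{appl}. Two lemmas and the optimality example are postponed to Section~\ref{details}.

\section{\bf General Strategy}\label{strategy}

The proofs in~\cite{Br2,BD,Xie1,Xie2} specialize the equations until symmetric differential forms can be written down. A given variety offers no such freedom. We start instead from Siu's inequality, which was used for this problem in~\cite{Br1,CR}, and from the Grassmannian technique of Riedl--Yang~\cite{RY}, of which Lemma~\ref{forget} is a variant.

Suppose that general sections of $Y$ carry curves violating ampleness. These curves sweep out a family of tangent lines of small codimension. Since $Y$ is fixed, we know nothing else about this family, so we must control {\sl all} families of small codimension. We do so by showing that their multidegrees grow quickly.

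The multidegrees satisfy linear recurrences, whose coefficients are Segre classes of the normal bundle. When that bundle has a positive part of large rank, Cramer's rule turns the recurrences into the required growth. This settles complete intersections.

In general the normal bundle has no visible positive part. However, if some family grows very slowly, then $\II$ creates such a part along it, and we reach a contradiction. The outcome is the modest growth rate $1/2$, valid for all families at once. A sharper count of sections converts this rate into a nefness statement with an absolute constant. That statement in turn yields arbitrarily fast growth.

\medskip\noindent
{\sl Conventions.} Varieties are integral and projective, possibly over an extension of $\K$. The bundle $\PP(E)$ parametrizes lines in $E$. A $\QQ$-divisor class is {\sl $\QQ$-effective} if some positive multiple has a nonzero section. We write $s_\lambda(E)$ for the Schur polynomial in the Chern roots of $E$, so that $1/c(E)=\sum_p(-1)^ps_p(E)$. If $E$ is globally generated, then $s_\lambda(E)$ has nonnegative degree on effective cycles~\cite[Example~12.1.7]{Ful}.

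\section{\bf Multidegrees Produce Ample Sections}\label{multi}

\subsection{Tangent lines}
Let $Y\subset\PP^M=\PP(V)$ be smooth of dimension $m$, with hyperplane class $x$. The affine tangent bundle $\hT\subset V\otimes\OO_Y$ satisfies:
\[
0\to\OO(-1)\to\hT\to T_Y(-1)\to0,
\qquad
Q:=V/\hT=N_{Y/\PP^M}(-1).
\]
The variety $\hTT:=\PP(\hT)\subset Y\times\PP^M$ has dimension $2m$ and contains the diagonal $\Delta\cong Y$. Let $y$ be the hyperplane class of the second factor. The {\sl multidegrees} of a subvariety $W\subset\hTT$ of codimension $r\leqslant m$ are:
\[
\gamma_i=\gamma_i(W):=x^{m-i}\,y^{m-r+i}\cdot W
\qquad(0\leqslant i\leqslant m),
\]
and $\gamma_i:=0$ for $i<0$. If the image of $W$ in $Y$ has codimension $s$, then $s\leqslant r$, and $\gamma_s$ is the first nonzero multidegree. The Khovanskii--Teissier inequalities (\cite[\S1.6]{Laz},~\cite{Cut}), applied to ample perturbations of $x$ and $y$, give:
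\begin{equation}\label{KT}
\gamma_{i-1}\,\gamma_{l+1}\leqslant\gamma_i\,\gamma_l
\qquad(i\leqslant l<m).
\end{equation}

On $\TT:=\PP(T_Y)$, let $S\subset\hT$ be the rank two bundle of tangent lines. Put $u:=c_1(S^*)$ and $v:=u-x$, so that $c(S^*)=(1+x)(1+v)$. The class $u$ is globally generated, and $u+x$ is ample. For a transverse linear section $X$ of codimension $k$, the variety $\PP(T_X)\subset\TT$ is the zero scheme of $k$ sections of $S^*$. The bundle $\Omega_X(-a)$ is ample, or nef, exactly when $u-(a+2)x$ is so on $\PP(T_X)$.

A subvariety $W\subset\TT$ of codimension $r$ determines a subvariety $\widehat W\subset\hTT$ of the same codimension, namely the birational image of $\PP(S|_W)$. The class $y^{j+1}$ pushes forward to $v^j+v^{j-1}x+\cdots+x^j$ on $W$. Hence, whenever the exponents are nonnegative:
\begin{equation}\label{diff}
x^{m-i}\,v^{m-r+i-1}\cdot W=\gamma_i(\widehat W)-\gamma_{i-1}(\widehat W).
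\end{equation}

\subsection{Generic sections}
Let $W$ be a variety over a field $K$, and let $F$ be a vector bundle generated by a finite-dimensional space $U$. The zero scheme of the tautological section in $W\times U$ is a vector bundle over $W$, regularly embedded with normal bundle $F$. Its fibre over the generic point of $U$ is the {\sl generic section} of $W$ by $F$. It is either empty or a variety over $K(U)$. It represents $c_{\rm top}(F)\cap[W]$, and it is flat over $W$.

\begin{Lemma}\label{forget}
Let $F$ be a rank two bundle on a variety $P$ over $\K$, generated by $U$. Denote by a subscript $j$ the generic section by $F^{\oplus j}$. Let $C\subset P_k$ be an integral curve, and let $W\subset P$ be the closure of the image of its generic point. Then:
\[
k':=3k+1-\dim W\ \leqslant\ k.
\]
If $k'\geqslant0$, then $\dim W_{k'}>0$, and every divisor class on $P$ which is $\QQ$-effective on $W_{k'}$ has nonnegative degree on $C$.
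\end{Lemma}

\begin{proof}
Write the generic point of $C$ as $(w,\ell_1,\dots,\ell_k)\in W\times U^k$, and let $g=\dim U$. Its field has transcendence degree $kg+1$ over $\K$. Each $\ell_i$ lies in the $(g-2)$-dimensional space of sections vanishing at $w$. Call $I\subset\{1,\dots,k\}$ {\sl free} if $\K(w,\ell_I)$ has transcendence degree $\dim W+|I|(g-2)$. Subsets of free sets are free.

Take a maximal free set $I$. Each remaining $\ell_i$ has transcendence degree at most $g-3$ over $\K(w,\ell_I)$, so:
\[
kg+1\leqslant\dim W+k(g-2)-(k-|I|).
\]
This says that $|I|\geqslant k'$. Now shrink $I$ to cardinality $k'$. Then $(w,\ell_I)$ is the generic point of the universal zero scheme in $W\times U^{k'}$. Thus $C$ maps to $W_{k'}$, generic point to generic point, and it embeds there after extension of scalars. A nonzero section on $W_{k'}$ therefore pulls back to a nonzero section on $C$.
\end{proof}

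Part {\bf(i)} of the next lemma is Siu's inequality~\cite[Theorem~2.2.15]{Laz}. Part {\bf(ii)}, with $e\geqslant j$, replaces its dimensional factor by an absolute constant. Both are proved in Subsection~\ref{pfcount}.

\begin{Lemma}\label{count}
Let $A,B$ be globally generated line bundles on a variety $Z$, and let $\tau>0$ be rational.
\begin{itemize}
\item[\bf(i)] If $\dim Z=j\geqslant1$ and $A^j>j\,\tau\,A^{j-1}B$, then $A-\tau B$ is $\QQ$-effective.
\item[\bf(ii)] If $\dim Z=j+e$ and $A^{j+e}>\binom{j+e}{e}\tau^eA^jB^e$, then $A-\tau B$ is $\QQ$-effective on the generic section of $Z$ by $B^{\oplus e}$, provided this section is nonempty.
\end{itemize}
\end{Lemma}

\subsection{The criterion}

\begin{Proposition}\label{criterion}
Put $\ell=3n-2$ and $\rho=2\ell(a+2)$, and assume $m\geqslant\ell$. Suppose that every subvariety of $\hTT$ of codimension $r\leqslant2n-2$ satisfies:
\[
\gamma_i\geqslant\rho\,\gamma_{i-1}\qquad(1\leqslant i\leqslant\ell-r).
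\]
Then $\Omega_X(-a)$ is ample for a general $n$-dimensional linear section $X$ of $Y$.
\end{Proposition}

\begin{proof}
Choose a rational $\tau$ with $a+2<\tau<\rho/(2\ell-1)$. Since $u+x$ is ample and ampleness is open in families, it suffices to show that $u-\tau x$ is nef on the generic section $\TT_{m-n}$, where $F=S^*$ and $U=V^*$.

Let $C\subset\TT_{m-n}$ be a curve. Lemma~\ref{forget} provides $W\subset\TT$ of codimension $r\leqslant2n-2$, with $k'=m-\nu$ for $\nu=\ell-r$. The variety $W_{k'}$ has dimension $j=2\nu-1-r\leqslant2\ell-1$. By~\eqref{diff}, its intersection numbers are:
\[
g_b:=x^bv^{j-b}\cdot W_{k'}=\gamma_{\nu-b}(\widehat W)-\gamma_{\nu-b-1}(\widehat W).
\]
The hypothesis gives $g_b\geqslant(\rho-1)g_{b+1}\geqslant0$. The $g_b$ are not all zero, because $u+x$ is ample. Expanding $u=x+v$, we get $u^j>0$ and $u^j\geqslant\rho\,u^{j-1}x$ on $W_{k'}$. By Lemma~\ref{count}{\bf(i)}, the class $u-\tau x$ is $\QQ$-effective there. Hence $(u-\tau x)\cdot C\geqslant0$.
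\end{proof}

\section{\bf An Elimination Trick}\label{elim}

\begin{Lemma}\label{cramer}
Let $s_0=1,s_1,s_2,\dots$ and $G_0,G_1,\dots$ be elements of a commutative ring. Put $s_p=0$ for $p<0$, and $s_\mu=\det(s_{\mu_i-i+j})$ for a partition $\mu$. Suppose that:
\[
\sum_l(-1)^l\,G_l\,s_{p-l}=0\qquad(q\leqslant p<q+k).
\]
Let $\lambda$ be the rectangle with $k$ rows of length $q$. Then, for $0\leqslant i<k$:
\[
G_i\,s_\lambda=\sum_{l=k}^{q+k-1}\pm\,G_l\,s_{\mu(i,l)},
\]
where $\mu(i,l)\subset\lambda$ is a partition of size $|\lambda|-(l-i)$.
\end{Lemma}

\begin{proof}
Consider the rows $\mathsf R_l=(s_{p-l})_{q\leqslant p<q+k}$, which vanish for $l\geqslant q+k$. For $l_1<\cdots<l_k<q+k$, the determinant of $\mathsf R_{l_1},\dots,\mathsf R_{l_k}$ is $s_\mu$ with $\mu_j=q-1+j-l_j$. In the determinant of $\mathsf R_0,\dots,\mathsf R_{k-1}$, replace $\mathsf R_i$ by the zero row $\sum_l(-1)^lG_l\mathsf R_l$, and expand.
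\end{proof}

The next lemma makes the right-hand side small. Its proof is in Subsection~\ref{pfbox}.

\begin{Lemma}\label{box}
Let $E$ be a globally generated bundle and $x$ a globally generated divisor class. Let $\delta_1,\dots,\delta_c\geqslant\delta>0$ be rational. Evaluate Schur polynomials on the Chern roots of $E$ together with $\delta_1x,\dots,\delta_cx$. If $\lambda$ has at most $k\leqslant c$ rows and $\mu\subset\lambda$, then on effective cycles of dimension $|\lambda|$:
\[
x^{|\lambda|-|\mu|}\,s_\mu\ \leqslant\ \theta^{|\lambda|-|\mu|}\,s_\lambda,
\qquad
\theta:=\frac{|\lambda|}{\delta\,(c-k+1)}.
\]
\end{Lemma}

\begin{Proposition}\label{growth}
Let $Y$ be a smooth complete intersection of codimension $c$ and degrees $d_j\geqslant d\geqslant2$. Every subvariety $W\subset\hTT$ of codimension $r$ satisfies:
\[
\gamma_i\ \geqslant\ \frac{(d-1)(c-i+1)}{2\,i\,(r+1)}\,\gamma_{i-1}
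\qquad\big(1\leqslant i\leqslant\min\{c,m-r\}\big).
\]
\end{Proposition}

\begin{proof}
The quotient $\hT/\OO(-y)$ has rank $m$. Therefore, on $\hTT$:
\begin{equation}\label{groth}
\sum_jc_j(\hT)\,y^{p-j}=0\qquad(p>m).
\end{equation}
Here $Q=\bigoplus\OO(\delta_j)$ with $\delta_j=d_j-1$. So $c_j(\hT)=(-1)^js_jx^j$, where now $s_\mu$ denotes the number $s_\mu(\delta_1,\dots,\delta_c)$. Intersecting~\eqref{groth} with $W$ and a power of $x$ gives:
\[
\sum_l(-1)^l\gamma_l\,s_{p-l}=0\qquad(r<p\leqslant m).
\]
Apply Lemma~\ref{cramer} with $q=r+1$, $k=i$. Then apply Lemma~\ref{box} on $\PP^{|\lambda|}$, with $E=0$ and $\delta=d-1$. Since $s_\lambda>0$, we obtain:
\[
\gamma_{i-1}\leqslant\sum_{j=1}^{q}\theta^j\,\gamma_{i-1+j}.
\]
If $\gamma_i<\gamma_{i-1}/(2\theta)$, then by~\eqref{KT} the right-hand side is at most $\sum_{j=1}^q2^{-j}\gamma_{i-1}<\gamma_{i-1}$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ci}]
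Let $\ell=3n-2$ and $1\leqslant i\leqslant\ell-r$. Then:
\[
\frac{c-i+1}{r+1}\geqslant1+\frac{c-\ell}{r+1}\geqslant\frac c\ell.
\]
So the ratio in Proposition~\ref{growth} is at least $(d-1)c/(2\ell^2)\geqslant2\ell(a+2)$, and Proposition~\ref{criterion} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{translates}]
Put $n=N-c$, so that $c\geqslant3n-2$. Write the equations of the $H_i$ in $c$ disjoint sets of $N+1$ variables. They define a complete intersection $J$. It is singular only where one set of variables vanishes, which happens in codimension $N>3n-2$. Theorem~\ref{ci} thus applies to a general $(3n-2)$-dimensional linear section of $J$. Finally, a general $\PP^N$ in the ambient space of $J$ is the image of $(g_1^{-1},\dots,g_c^{-1})$, and it meets $J$ in $\bigcap g_iH_i$.
\end{proof}

\section{\bf Hidden Positivity of the Normal Bundle}\label{hidden}

We say that $Y$ is {\sl strongly curved} if $\II(p,p')\neq0$ for all nonzero tangent vectors $p,p'$ at the same point. Given an integer $L\geqslant1$, we fix throughout this section:
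\begin{gather*}
k=2L+1,\qquad b=k^2+k-1,\qquad\eta=\tfrac18\,(80k^2)^{-2k},\qquad e=16\,b/\eta^2,\\
R=L+b+(2e+b)/\eta,\qquad m_0(L)=L+40\,k^2R.
\end{gather*}
Note that $m_0(L)\leqslant(2L)^{CL}$ for an absolute constant $C$.

\begin{Proposition}\label{half}
If $Y$ is strongly curved and $m\geqslant m_0(L)$, then every subvariety $W\subset\hTT$ of codimension at most $L$ satisfies:
\[
\gamma_i\geqslant\tfrac12\,\gamma_{i-1}\qquad(1\leqslant i\leqslant L).
\]
\end{Proposition}

\begin{proof}
Assume that one of these inequalities fails for $W$.

\medskip\noindent
{\em Step 1: flattening.}
Let $s$ be the codimension of the image of $W$ in $Y$, and let $f\geqslant m-L$ be the dimension of the generic fibre. Cut this image down to dimension $R$ by generic hyperplanes. Then flatten the family over it, by taking the closure of the graph of its rational map to the Hilbert scheme. We obtain an $R$-dimensional variety $B$ mapping to $Y$, and a variety $W'\subset\PP(\hT_B)$, flat over $B$ of relative dimension $f$. By the projection formula:
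\[
\sigma_j:=y^{f+j}x^{R-j}\cdot W'=\gamma_{s+j}\qquad(0\leqslant j\leqslant R).
\]
Let $\nu\geqslant1$ be minimal with $\sigma_\nu\leqslant\frac12\sigma_{\nu-1}$. Then $\nu\leqslant L$ and $\sigma_{\nu-1}>0$.

\medskip\noindent
{\em Step 2: making $y$ almost proportional to $x$.}
For $i\leqslant R-b$, let $Z_i$ be the generic section of $W'$ by $f+i$ copies of $\OO(y)$ and $R-i-b$ copies of $\OO(x)$. If $\sigma_i>0$, it is a variety of dimension $b$, with $x^b\cdot Z_i=\sigma_i$. We claim that for some such $i$ and some rational $\rho\in[0,\frac12]$:
\begin{equation}\label{window}
\text{both classes }\ \eta x\pm(y-\rho x)\ \text{ are $\QQ$-effective on }Z:=Z_i.
\end{equation}

If $\sigma_j=0$ for some $j\leqslant R-b$, choose $i<j$ with $\sigma_i>0=\sigma_{i+1}$. Lemma~\ref{count}{\bf(i)} then gives~\eqref{window} with $\rho=0$.

Otherwise, the ratios $\rho_j=\sigma_j/\sigma_{j-1}$ are nonincreasing and lie in $(0,\frac12]$ for $\nu\leqslant j\leqslant R-b$. This range contains $1/\eta$ consecutive intervals of length $2e+b$. On one of them, say $[i-e,\,i+b+e]$, all the ratios lie in $[\rho-\eta/2,\rho]$, where $\rho:=\rho_{i-e}$. Moreover:
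\[
\binom{b+e}{e}=\sum_j\binom bj\binom ej\leqslant\exp\big(2\sqrt{be}\,\big)=\exp(e\eta/2)\leqslant(1+\eta)^e.
\]
Now apply Lemma~\ref{count}{\bf(ii)} twice. If we omit $e$ of the copies of $\OO(x)$, the two numbers to compare are $\sigma_{i+b+e}$ and $\sigma_{i+b}$. Since $(1+\eta)(\rho-\eta)<\rho-\eta/2$, the class $y-(\rho-\eta)x$ is $\QQ$-effective on $Z$; this is trivial when $\rho\leqslant\eta$. If we omit $e$ of the copies of $\OO(y)$, the two numbers are $\sigma_{i-e}$ and $\sigma_i$. Since $(1+\eta)\rho<\rho+\eta$, the class $x-y/(\rho+\eta)$ is $\QQ$-effective on $Z$. This proves~\eqref{window}.

The preimage of $\Delta$ in $W'$ has dimension at most $R$, and $f>b$. Hence $Z$ avoids $\Delta$.

\medskip\noindent
{\em Step 3: multidegrees as operators.}
For any scheme $Z'$ over $B$, let $\pi\colon W'\times_BZ'\to Z'$ be the projection, and let $y'$ be the class $y$ on the factor $W'$. Define operators on the rational Chow groups of $Z'$ by:
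\[
\Gamma_j\cap\alpha:=\pi_*\big(y'^{\,f+j}\cap\pi^*\alpha\big).
\]
They vanish for $j<0$, and $\Gamma_0$ is multiplication by a positive integer. They preserve effective classes. By base change and the projection formula, they commute with flat pull-backs, with Chern classes and with one another.

Consider the generic section of $W'$ by $f+\nu-1$ copies of $\OO(y)$. By Lemma~\ref{count}{\bf(i)} and the choice of $\nu$, the class $Rx-y$ is $\QQ$-effective on it. Multiply by powers of $y$, push forward to $B$, and pull back by the flat map $Z\to B$. After an extension of scalars, we find that:
\begin{equation}\label{slow}
(R\,x\,\Gamma_j-\Gamma_{j+1})\cap[Z]\ \text{ is effective}\qquad(j\geqslant\nu-1).
\end{equation}

For operators $\alpha,\beta$ of the same degree on $Z$, write $\alpha\ll\beta$ if $|\alpha\,\omega\cdot Z|\leqslant\beta\,\omega\cdot Z$ for every $\omega$ of complementary degree which is a monomial in $x,y,\Gamma_0,\Gamma_1,\dots$ times a Schur class of a globally generated bundle. Put:
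\[
\varepsilon:=y-\rho x,\qquad h:=x-y,\qquad P_p:=\sum_{j_1+j_2=p}\Gamma_{j_1}\Gamma_{j_2}.
\]
By~\eqref{window}, we have $\varepsilon\ll\eta x$ and $y\ll x$. Expanding into monomials in $x$ and $y$, while keeping one factor $\varepsilon$ if there is one, we get:
\begin{equation}\label{small}
h^j\ll2^jx^j,\qquad\varepsilon^ih^{j-i}\ll\eta\,2^jx^j\quad(1\leqslant i\leqslant j).
\end{equation}
If $j_1+j_2\geqslant k$, then one of $j_1,j_2$ is at least $\nu$. So~\eqref{slow} gives:
\begin{equation}\label{slowP}
P_{p+1}\ll2R\,x\,P_p\qquad(p\geqslant k-1).
\end{equation}

\medskip\noindent
{\em Step 4: the hidden positive part.}
Since $Z$ avoids $\Delta$, the tautological line $\OO(-y)\subset\hT$ defines a subbundle $\OO(x-y)\subset T_Y$ on $Z$. As $Y$ is strongly curved, contracting $\II$ with this line gives an exact sequence of vector bundles on $Z$:
\[
0\to T_Y(-y)\to Q\to Q_1\to0.
\]
The bundle $E:=Q_1\oplus V/\OO(-y)$ is globally generated. We also have $c(\hT)c(Q)=1$ and $0\to\OO(-y)\to\hT(h)\to T_Y(-y)\to0$. Hence:
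\begin{equation}\label{chern}
c(\hT)\,c\big(\hT(h)\big)\,c(E)=1.
\end{equation}

Let $t$ be a formal variable, and let $\Gamma(t)=\sum\Gamma_jt^j$. By~\eqref{groth}, the product $\Gamma(t)\,c_t(\hT)$ is a polynomial of degree at most $m-f\leqslant L$. We may also view $W'\times_BZ$ inside $\PP(\hT(h))$, where the tautological class is $y'-h$. The corresponding series $\Gamma'(t)$ has the same property with respect to $c_t(\hT(h))$. Expanding $(y'-h)^{f+j}$ yields:
\[
\Gamma'(t)=(1+ht)^{-f-1}\,\Gamma(\zeta),\qquad\zeta:=\frac t{1+ht}.
\]
Put $c:=f+1$ and $\delta:=1-\rho\geqslant\frac12$. Since $\delta x-h=\varepsilon$, we may define:
\begin{equation}\label{G}
\sum_lG_l\,t^l:=\Gamma(t)\,\Gamma'(t)\,(1+\delta xt)^c=\Gamma(t)\,\Gamma(\zeta)\,(1+\varepsilon\zeta)^c.
\end{equation}
By~\eqref{chern}, the quotient of this series by $c_t(E)(1+\delta xt)^c$ is a polynomial of degree at most $2L<k$. From now on, evaluate Schur polynomials on the Chern roots of $E$ together with $c$ copies of $\delta x$. Lemma~\ref{cramer} applies with $q=k$. For the square $\lambda$ of side $k$, it gives:
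\begin{equation}\label{identity}
G_i\,s_\lambda=\sum_{l=k}^{2k-1}\pm\,G_l\,s_{\mu(i,l)}\qquad(0\leqslant i<k).
\end{equation}

\medskip\noindent
{\em Step 5: the contradiction.}
Let $T:=c/(20k^2)$, so that $T\geqslant2R\geqslant20k$. The constant of Lemma~\ref{box} satisfies $\theta\leqslant4k^2/c=1/(5T)$. By~\eqref{G}:
\[
G_l-P_l=\sum_{j=1}^l\ \sum_{j_1+j_2=l-j}\Gamma_{j_1}\Gamma_{j_2}\sum_{p=0}^j\binom cp\binom{-j_2-p}{j-p}\varepsilon^ph^{j-p}.
\]
For $l<2k$, the last binomial coefficient has absolute value at most $(2k)^{j-p}$. So~\eqref{small} and the value of $\eta$ give:
\begin{equation}\label{error}
G_l-P_l\ll\sum_{j=1}^le_j\,T^jx^jP_{l-j},
\qquad
e_j:=5^{-j}+\eta\,(80k^2)^j,
\qquad
\sum_{j=1}^{2k}e_j\leqslant\tfrac12.
\end{equation}

For $0\leqslant p<k$, set $n_p:=P_p\,x^{k-1-p}s_\lambda\cdot Z\geqslant0$. Lemma~\ref{box} with $\mu=\varnothing$ shows that $n_0>0$. Choose $i<k$ maximizing $n_i/T^i$; then $n_i>0$. Multiply~\eqref{identity} by $x^{k-1-i}$ and evaluate on $Z$. By~\eqref{error}, the left-hand side is at least $n_i/2$.

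On the right-hand side, let $\mu=\mu(i,l)$. For every $p\leqslant l$, we have:
\[
P_p\,x^{l-p+k-1-i}\,s_\mu\cdot Z\ \leqslant\ \theta^{\,l-i}\,T^{\,p-i}\,n_i.
\]
For $p<k$ this follows from Lemma~\ref{box} and the choice of $i$. For $p\geqslant k$ one first reduces to $p=k-1$ by~\eqref{slowP}. By~\eqref{error} again, the right-hand side is therefore at most:
\[
\tfrac32\sum_{l\geqslant k}(\theta T)^{l-i}\,n_i\ \leqslant\ \tfrac38\,n_i\ <\ \tfrac12\,n_i.
\]
This contradiction ends the proof.
\end{proof}

\section{\bf Applications of the Growth Estimate}\label{appl}

\subsection{Amplification}

\begin{Proposition}\label{amplify}
Let $N\geqslant1$, and let $Y$ be strongly curved of dimension $m\geqslant m_0(9N)$. Every subvariety of $\hTT$ of codimension $r\leqslant N$ satisfies:
\[
\gamma_i\geqslant\frac{N-r}{8\,i}\,\gamma_{i-1}\qquad(1\leqslant i\leqslant N).
\]
\end{Proposition}

\begin{proof}
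Take generic sections by copies of $F=\OO(x)\oplus\OO(y)$. We first show that $w:=y-x/8$ is nef on $\hTT_{m-N}$.

Given a curve $C$ there, Lemma~\ref{forget} provides $W\subset\hTT$ of codimension $r'<2N$, with $k'=m-\nu$ for $\nu=3N-1-r'$. The variety $W_{k'}$ has dimension $j=2\nu-r'<6N$, and $y^j\cdot W_{k'}=\gamma_\nu(W)$. Since $W_{k'}$ is nonempty, the image of $W$ in $Y$ has codimension at most $\nu$. Proposition~\ref{half} with $L=9N$ then gives $\gamma_\nu(W)>0$. For $e=6N$, it also gives:
\[
\gamma_{\nu+e}(W)\geqslant2^{-e}\,\gamma_\nu(W)>\binom{j+e}{e}\,8^{-e}\,\gamma_\nu(W).
\]
Omit $e$ of the copies of $\OO(x)$ and apply Lemma~\ref{count}{\bf(ii)}. It follows that $w$ is $\QQ$-effective on $W_{k'}$, whence $w\cdot C\geqslant0$.

Now let $W$ be any subvariety of codimension $r\leqslant N$, and consider:
\[
\varphi(\tau):=(w+\tau x)^{N-r+i}\,x^{N-i}\cdot W_{m-N}.
\]
This polynomial has nonnegative coefficients, because $w$ and $x$ are nef. Its degree is at most $i$, because $W_{m-N}$ lies over a variety of dimension $N$. Therefore $\frac18\varphi'(\frac18)\leqslant i\,\varphi(\frac18)$. It remains to note that $\varphi(\frac18)=\gamma_i$ and $\varphi'(\frac18)=(N-r+i)\,\gamma_{i-1}$.
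\end{proof}

\subsection{Proof of Theorem~\ref{main} (i)}

\begin{Observation}\label{curved}
A general linear section $Y'$ of $Y$ of dimension $m'\leqslant\kappa(Y)/3$ is strongly curved.
\end{Observation}

\begin{proof}
Write $\kappa=\kappa(Y)$. The set of vectors $p\in T_Y$ with $\II(p,p)=0$ has dimension at most $2m-\kappa$. Over each point of $Y$, this set is cut out of the cone $\{(p,p'):\II(p,p')=0\}$ by the $m$ linear equations $p=p'$. So the union of these cones has dimension at most $3m-\kappa$. The pairs of distinct directions in it thus form a family of dimension at most $3m-\kappa-2<3(m-m')$, and the flex lines form a family of dimension at most $2m-\kappa-1<2(m-m')$.

A plane imposes three conditions on a hyperplane, and a line imposes two. Hence no such pair, and no flex line, is tangent to $Y'$. Finally, the second fundamental form of $Y'$ is the restriction of that of $Y$.
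\end{proof}

Put $\ell=3n-2$, and define:
\[
N:=16\,(a+2)\,\ell^2+2n,\qquad\kappa_0(n,a):=3\,m_0(9N).
\]
If $\kappa(Y)\geqslant\kappa_0(n,a)$, Observation~\ref{curved} provides a strongly curved linear section $Y'$ of dimension $m_0(9N)$. For $r\leqslant2n-2$ and $i\leqslant\ell$, the ratio in Proposition~\ref{amplify} is at least $2\ell(a+2)$. By Proposition~\ref{criterion}, the bundle $\Omega_X(-a)$ is ample for a general $n$-dimensional section $X$ of $Y'$. By openness, the same holds for a general section of $Y$. The stated size of $\kappa_0(n,0)$ follows from that of $m_0$. \qed

\subsection{Proof of Theorem~\ref{main} (ii)}
Here $\kappa:=\kappa(Y)<m$, so $\mathsf{Flex}(Y)$ has a component $W\subset\TT$ of codimension $\kappa$. Let $[p]$ be a general point of $W$, lying over $z\in Y$. Differentiate $\II(p,p)=0$ along the fibre $W_z$. We see that $\II(p,\cdot)$ vanishes on a subspace of codimension at most $\kappa$, so its rank is at most $\kappa$.

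At the points of the line $[p]$ other than $z$, the second projection $\hTT\to\PP^M$ has rank $m+\operatorname{rank}\II(p,\cdot)$. By generic smoothness, the image of $\widehat W$ in $\PP^M$ has dimension at most $m+\kappa$. Therefore $\gamma_i(\widehat W)=0$ for $i>2\kappa$. Choose $\nu\leqslant2\kappa+1\leqslant n$ with $\gamma_\nu=0<\gamma_{\nu-1}$. By~\eqref{diff}, the generic section of $W$ by $m-n$ copies of $S^*$ satisfies:
\[
x^{n-\nu}\,v^{n+\nu-1-\kappa}\cdot W_{m-n}=-\gamma_{\nu-1}<0.
\]
So $v$ is not nef on $\TT_{m-n}$. In a proper family, nefness on one fibre implies nefness on the generic fibre. Hence no transverse section has $\Omega_X(1)$ nef. \qed

\begin{proof}[Proof of Corollary~\ref{cor}]
In case {\bf(1)} there is no flex line. In case {\bf(2)} every flex line lies in $Y$. In case {\bf(3)}, Theorem~\ref{main}{\bf(ii)} with $n=m$ gives $m\leqslant2\kappa(Y)$. So in each case $\kappa(Y)\geqslant\kappa_0$.
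\end{proof}

\section{\bf Some Technical Details}\label{details}

\subsection{Proof of Lemma~\ref{count}}\label{pfcount}
For {\bf(ii)}, extend scalars so that the generic section $Z'$ lies in $Z$; the scheme $Z$ stays integral. Suppose that $A-\tau B$ is not $\QQ$-effective on $Z'$, and take $p$ large with $\tau p$ integral. Then $h^0(Z',pA-lB)$ vanishes for $l\geqslant\tau p$, and is at most $h^0(Z',pA)$ for $l\geqslant0$. The normal bundle of $Z'$ is $B^{\oplus e}$. Filtering sections by their order of vanishing along $Z'$, we get:
\[
h^0(Z,pA)\leqslant\sum_{l<\tau p}\binom{l+e-1}{e-1}\,h^0(Z',pA).
\]
As $p\to\infty$, asymptotic Riemann--Roch gives $A^{j+e}\leqslant\binom{j+e}e\tau^eA^jB^e$.

For {\bf(i)}, we may assume that $B$ is nontrivial. If $A-\tau B$ is not $\QQ$-effective on $Z$, then no nonzero section of $pA$ vanishes to order $\tau p$ along a generic member of $|B|$. The same count applies with $e=1$. \qed

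\subsection{Proof of Lemma~\ref{box}}\label{pfbox}
By iteration, we may assume that $\mu$ is $\lambda$ minus one box. Write $d_\alpha:=s_\alpha(\delta_1,\dots,\delta_c)\geqslant0$. With the Littlewood--Richardson coefficients, we have:
\[
s_\lambda=\sum_{\alpha,\beta}c^\lambda_{\alpha\beta}\,d_\alpha\,x^{|\alpha|}\,s_\beta(E),
\]
and every term is nonnegative on effective cycles. The operator $\sum_i\partial/\partial\delta_i$ annihilates the Vandermonde determinant. By the bialternant formula, it sends $d_\alpha$ to $\sum(\alpha_p+c-p)\,d_{\alpha'}$, where $\alpha'$ runs over the partitions obtained by removing one box from $\alpha$, and $p\leqslant k$ is the row of that box. Schur polynomials have nonnegative coefficients, so Euler's identity gives:
\[
|\alpha|\,d_\alpha\geqslant\delta\,(c-k+1)\sum_{\alpha'}d_{\alpha'}.
\]
Now fix $\alpha'$ and $\beta$. The sum of $c^\lambda_{\alpha\beta}$ over the $\alpha$ obtained by adding one box to $\alpha'$ is the coefficient of $s_\lambda$ in $s_{\alpha'}s_\beta s_1$. By Pieri's rule, it is at least $c^\mu_{\alpha'\beta}$. Summing up, we get $|\lambda|\,s_\lambda\geqslant\delta(c-k+1)\,x\,s_\mu$. \qed

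\subsection{Optimality of the dimension $3n-2$}
We use the Fermat-type complete intersections studied by Terasoma~\cite{Ter}. Let $n\geqslant2$, $m=3n-3$, $c\geqslant n$ and $M=m+c$. Fix distinct $\alpha_0,\dots,\alpha_M\in\K$. For $d$ invertible in $\K$, the equations:
\[
\sum_{j=0}^M\alpha_j^i\,z_j^d=0\qquad(0\leqslant i<c)
\]
define a smooth complete intersection $Y_d\subset\PP^M$ of dimension $m$.

\begin{Proposition}\label{optimal}
There is an integer $a$ such that, for all large $d$, no transverse $n$-dimensional linear section $X$ of $Y_d$ has $\Omega_X(-a)$ ample.
\end{Proposition}

\begin{proof}
Put $k=m-n=2n-3$. Let $\Sigma\subset\PP(T_{\PP^M})$ be the closure of the set of lines pointed at $z$ and joining $z$ to $(z_j\,\phi(\alpha_j))_j$. Here all $z_j\neq0$, and $\phi(t)=\sum_{p=1}^{n-1}\beta_p/(t-\tau_p)$ is general. The variety $\Sigma$ is independent of $d$ and invariant under the diagonal torus $G$. Its general fibre over $\PP^M$ has dimension at most $k$.

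By Lagrange interpolation, $z\in Y_d$ means that $z_j^d=P(\alpha_j)/\prod_{l\neq j}(\alpha_j-\alpha_l)$ for a polynomial $P$ of degree at most $m$. If the $\tau_p$ are distinct roots of $P$, then $P\phi$ is again such a polynomial, so the above line is tangent to $Y_d$. A component $W\subset\TT\cap\Sigma$ of this family dominates $Y_d$ and has codimension $2n-2$ in $\TT$. Its $G$-translates are dense in $\Sigma$. By~\eqref{diff} and Proposition~\ref{growth}, for large $d$ the generic section by $k$ copies of $S^*$ satisfies:
\[
x\cdot W_k=\gamma_{n-1}(\widehat W)-\gamma_{n-2}(\widehat W)>0.
\]
So $W_k$ is a curve.

The map $\Sigma_k\to\PP^M$ is generically finite, since $k$ general hyperplanes through a point cut a variety of dimension at most $k$ in a finite set. Hence $x$ is big on $\Sigma_k$, and $ax-u$ is $\QQ$-effective there for some $a$ independent of $d$. Spreading out, we find a dense open subset of the universal zero scheme over $\Sigma$, such that every curve in a fibre meeting this subset satisfies $(u-ax)\cdot C\leqslant0$. This property is preserved by $G$, so we may take the subset $G$-invariant. It then meets the universal zero scheme over $W$. Thus $(u-ax)\cdot W_k\leqslant0$. So $\Omega_X(-a)$ is not ample for the generic section, and by openness it is not ample for any section.
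\end{proof}

\begin{thebibliography}{99}

\bibitem{Br1} D.~Brotbek, {\em Hyperbolicity related problems for complete intersection varieties}, Compos. Math. {\bf 150} (2014), 369--395.

\bibitem{Br2} D.~Brotbek, {\em Symmetric differential forms on complete intersection varieties and applications}, Math. Ann. {\bf 366} (2016), 417--446.

\bibitem{BD} D.~Brotbek, L.~Darondeau, {\em Complete intersection varieties with ample cotangent bundles}, Invent. Math. {\bf 212} (2018), 913--940.

\bibitem{CR} I.~Coskun, E.~Riedl, {\em Effective bounds on ampleness of cotangent bundles}, arXiv:1810.07666.

\bibitem{Cut} S.~D.~Cutkosky, {\em Teissier's problem on inequalities of nef divisors over an arbitrary field}, arXiv:1304.1218.

\bibitem{Deb} O.~Debarre, {\em Varieties with ample cotangent bundle}, Compos. Math. {\bf 141} (2005), 1445--1459.

\bibitem{Deng} Y.~Deng, {\em On the Diverio--Trapani conjecture}, arXiv:1703.07560.

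\bibitem{Ful} W.~Fulton, {\em Intersection theory}, second edition, Springer, 1998.

\bibitem{GH} P.~Griffiths, J.~Harris, {\em Algebraic geometry and local differential geometry}, Ann. Sci. \'Ecole Norm. Sup. {\bf 12} (1979), 355--452.

\bibitem{Laz} R.~Lazarsfeld, {\em Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{RY} E.~Riedl, D.~Yang, {\em Applications of a Grassmannian technique in hypersurfaces}, arXiv:1806.02364.

\bibitem{Ter} T.~Terasoma, {\em Complete intersections of hypersurfaces: the Fermat case and the quadric case}, Japan. J. Math. {\bf 14} (1988), 309--384.

\bibitem{Xie1} S.-Y.~Xie, {\em On the ampleness of the cotangent bundles of complete intersections}, Invent. Math. {\bf 212} (2018), 941--996.

\bibitem{Xie2} S.-Y.~Xie, {\em Generalized Brotbek's symmetric differential forms and applications}, arXiv:1601.05133.

\end{thebibliography}

\end{document}
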